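\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\bR}{\mathbb R}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bK}{\mathbb K}\newcommand{\bL}{\mathbb L}\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Frac}{\operatorname{Frac}}\newcommand{\mult}{\operatorname{mult}}
\numberwithin{equation}{section}

\begin{document}
\title{Every variety has a canonical modification}
\author{Claude}
\date{Autonomous unpublished manuscript}

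\begin{abstract}
We prove that every normal variety over an algebraically closed field of positive characteristic has a canonical modification. In particular, every function field has a projective model with canonical singularities. We also prove that the canonical ring of a function field of general type is finitely generated. Both results hold in all dimensions and for all primes, and neither assumes resolution of singularities. The first step is a theorem of Jonsson--Musta\c{t}\u{a} type, which produces Abhyankar minimizers for log discrepancy functions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. In characteristic zero, Xu \cite{Xu} used the minimal model program to show that valuations solving certain minimization problems are quasi-monomial. This paper goes in the opposite direction. We prove a statement of that kind directly in characteristic $p$, and use it to construct birational models.

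\subsection{Canonical models}
A normal variety $Z$ has \emph{canonical singularities} if $K_Z$ is $\bQ$-Cartier and every prime divisor over $Z$ has log discrepancy at least $1$.

\begin{thm}\label{t-mod}
Let $X$ be a normal variety over $k$. There is a projective birational morphism $Z\to X$ such that $Z$ has canonical singularities and $K_Z$ is ample over $X$.
\end{thm}

The \emph{canonical ring} of a function field $K/k$ of dimension $n$ consists of the pluricanonical forms which are regular along every prime divisor on every normal model. We say that $K$ is \emph{of general type} if this ring has transcendence degree $n+1$.

\begin{thm}\label{t-gentype}
If $K$ is of general type, then its canonical ring is finitely generated. Its $\mathrm{Proj}$ is a model $Z$ of $K$ with canonical singularities and with $K_Z$ ample.
\end{thm}

In characteristic zero these theorems follow from \cite{Hir} and \cite{BCHM}. In characteristic $p$, resolution is established up to dimension three \cite{CP}. In higher dimension one has alterations \cite{dJ} and inseparable local uniformization \cite{Tem}, which change the function field, and Macaulayfication \cite{Kws}, which does not control discrepancies. Resolution in general has been announced in \cite{Tian}; we have not checked that work and do not use it. The minimal model program is known for threefolds when $p>5$ \cite{HX,Bir}, and partly for fourfolds \cite{HW,Wal}. As far as we know, Theorem \ref{t-mod} was open in each dimension $n\ge4$, even with ``log terminal'' in place of ``canonical'' and no condition on $K_Z$. Our method does not produce smooth models.

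\subsection{Minimizing valuations}
The Cartier operator defines a log discrepancy $A(v)$ for every real valuation $v$, with no reference to a resolution; see \cite{Can} and \S\ref{ss-logdisc}. The next theorem takes the place of resolution in our argument.

\begin{thm}\label{t-intro}
Let $K$ be a function field over an $F$-finite field $\kappa$, let $V\subset K$ be a finite-dimensional subspace, and let $S_m\subset V^m$ $(m\ge1)$ be subspaces, not all zero. Put $\sigma(v)=\inf_m v(S_m)/m$. If $A(w)<\infty$, then every neighborhood of $w$ contains an Abhyankar valuation $u$ with
$$A(u)+\sigma(u)\le A(w)+\sigma(w).$$
\end{thm}

This is a relative of the conjecture of Jonsson and Musta\c{t}\u{a} \cite{JM}, proved in characteristic zero in a weak form in \cite{Xu} and in full in \cite{BGM}. There the graded sequence enters with the opposite sign. With our sign, the characteristic zero statement follows by retracting to a log resolution. In characteristic $p$ we follow the outline of \cite{Xu}: we find approximate minimizers of bounded complexity and pass to a limit. The bound comes from Hilbert functions and a generic limit in the style of \cite{dFM}, instead of from complements.

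Theorem \ref{t-intro} shows that a canonical ring is log terminal away from its vertex, before it is known to be Noetherian. Section \ref{s-fg} proves that such rings are finitely generated. We first show that a higher Nash blow-up of the cone (cf.\ \cite{Yas}) determines a Zariski decomposition. We then contract the curves on which the positive part is trivial, using theorems of Keel, Koll\'ar and Cascini--Tanaka. The passage from Zariski decomposition to finite generation goes back to \cite{Kaw}, and our stability under the Cartier operator is an analogue of the saturation in \cite{Sho}. In place of vanishing theorems we use Proposition \ref{p-shilov}, which is modeled on the convexity of log canonical thresholds in \cite{XZ,BLQ}.

\section{Preliminaries}

\noindent\textbf{Notation and Conventions.} In Sections 2 and 3, $\kappa$ is an $F$-finite field and $K/\kappa$ is finitely generated of transcendence degree $n$. We write $P=[K:K^p]$ and $q=p^e$.

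\subsection{Valuations}
Valuations are trivial on $\kappa$, and real unless stated otherwise. They carry the topology of pointwise convergence. For $U\subset K$ put $v(U)=\inf_{f\in U}v(f)$. We write $\bar f\in\gr_vK$ for the initial form of $f$, and put
$$\bK_v=\Frac(\gr_vK),\qquad r(v)=n-\operatorname{tr.deg}_\kappa\bK_v\ge0.$$
A valuation of any rank is \emph{Abhyankar} if $r(v)=0$. By Abhyankar's inequality this property passes to subfields. A nontrivial valuation has $r(v)<n$. A \emph{divisorial} valuation is a positive multiple of $\ord_E$, for a prime divisor $E$ on a normal model. A subfield $\kappa(z_1,\dots,z_d)$ is \emph{$v$-free} if the $\bar z_i$ are algebraically independent.

\subsection{Log discrepancy}\label{ss-logdisc}
A \emph{Cartier map} is a nonzero additive map $\varphi\colon K\to K$ with $\varphi(a^pf)=a\varphi(f)$. Put
$$A(v)=A_\varphi(v)=\sup_{\varphi(f)\ne0}\frac{v(f)-p\,v(\varphi(f))}{p-1}.$$
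This function is homogeneous and lower semicontinuous, and
\begin{equation}\label{e-basic}
q\,v(\varphi^e(f))\ge v(f)-(q-1)A(v).
\end{equation}
Every other Cartier map is $\varphi(g\,\cdot)$ with $g\in K^\times$, and has log discrepancy $A(v)-v(g)/(p-1)$. If $K$ has a $v$-orthogonal basis over $K^p$, the supremum is attained on that basis.

Suppose $\varphi$ generates $\operatorname{Hom}(F_*\cO,\cO)$, where $\cO$ is a regular local ring of $K$ with parameters $y_i$. A valuation monomial in the $y_i$ then has $A(v)=\sum v(y_i)$. The supremum is attained at a unit multiple of $\prod y_i^{p-1}$ whose image is a unit. In particular, if $\kappa$ is perfect and $\varphi_\theta(f)=\mathrm C(f\theta)/\theta$, where $\mathrm C$ is the Cartier operator and $\theta\neq0$ is an $n$-form, then $A_\theta(\ord_E)=1+\ord_E\theta$.

Bases $(y_j)$ and $(y_j^*)$ of $K$ over $K^p$ are \emph{dual} if $\varphi(y_iy^*_j)=\delta_{ij}$. Then
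\begin{equation}\label{e-dual}
f=\sum_j\varphi(y_jf)^p\,y_j^*.
\end{equation}
A \emph{chart} is a finitely generated $\kappa$-algebra $R$ with fraction field $K$ which is stable under $\varphi$ and contains a pair of dual bases. It is free over $R^p$, hence regular, and $\varphi$ generates $\operatorname{Hom}(F_*R,R)$. By inverting denominators, we see that any finite subset of $K$ lies in a chart.

Fix a chart $R$ with generators, and let $V_j$ be the span of the monomials of degree at most $j$. Then $\dim V_j\asymp j^n$. Since $F_*R$ is finite, $\varphi(V_j)\subset V_{j/p+C_0}$ for some $C_0$.

\begin{lem}\label{l-compact}
If $0\ne f\in R$, then $1\in\varphi^e(Rf)$ for large $e$. The set $\mathrm{Val}^b=\{v: v(V_1)\ge-b,\ A(v)\le b\}$ is compact.
\end{lem}
\begin{proof}
The ideal $\varphi^e(Rf)$ is the smallest $I$ with $f\in I^{[q]}$. These ideals increase, and their union is $R$ by Krull's intersection theorem. By \eqref{e-basic}, each $v(f)$ is therefore bounded on $\mathrm{Val}^b$. This set is also closed under pointwise limits.
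\end{proof}

Let $T^e(f)$ be the set of images of $f$ under the $e$-fold composites of the maps $\varphi(y_j\,\cdot)$.

\begin{lem}\label{l-root}
If $A(v)$, $|v(y_j)|$ and $|v(y_j^*)|$ are at most $b$, then $|v(T^e(f))-v(f)/q|\le2b$ for all $f\neq0$ and all $e$.
\end{lem}
\begin{proof}
By \eqref{e-basic} and \eqref{e-dual}, $|v(T^1(f))-v(f)/p|\le b$. Now iterate.
\end{proof}

\begin{cor}\label{c-cont}
Let $\mathcal Q$ be a nonempty set of pairs $(g,m)$ with $m\geq1$ and $0\ne g\in V_m$. Then $Q(v)=\inf_{\mathcal Q}v(g)/m$ is continuous on $\mathrm{Val}^b$.
\end{cor}
\begin{proof}
Fix $l\geq1$. For each pair choose $j/q$ so close to $l/m$ that $v(g^j)/q$ is within $1$ of $lv(g)/m$ on $\mathrm{Val}^b$. The sets $T^e(g^j)$ together span a subspace $U_l\subset V_{l+C}$, and $|v(U_l)-lQ(v)|$ is bounded independently of $l$. So $Q$ is the uniform limit of the continuous functions $v(U_l)/l$.
\end{proof}

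\subsection{Abhyankar valuations}
\begin{thm}[{\cite{Cut}}]\label{t-cut}
Let $\omega$ be an Abhyankar valuation of $K/\kappa$, of any rank, and fix finitely many elements of $K^\times$. Then $\omega$ dominates a regular local ring $\cO$ of a model of $K$, with parameters $y_i$ whose values are $\bZ$-linearly independent, such that each given element is a unit times a Laurent monomial in the $y_i$.
\end{thm}

We always include among the given elements the generators of $R$, and an element comparing $\varphi$ with a generator of $\operatorname{Hom}(F_*\cO,\cO)$. The latter is monomialized last. This needs only toric blow-ups, since the values of the $y_i$ are independent, and these change the generator by a monomial. On the cone of monomial valuations, $A$ is then a rational linear form, and $v\mapsto v(f)$ is concave for $f\in R$.

Let $u$ be a real Abhyankar valuation. It lies in the interior of such a cone and has $\bQ$-independent weights. So if $u$ is nontrivial and $A(u)\le0$, then $u$ is a limit of divisorial valuations with $A\le0$. Also, the supremum defining $A(u)$ is attained. Hence $\varphi$ induces a nonzero map on $\gr_uK$, which extends to a Cartier map $\bar\varphi$ of $\bK_u$.

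\begin{lem}\label{l-deform}
Let $K_0$ be $u$-free, and let $\nu$ be a divisorial valuation of $\bK_u$ trivial on $\Frac(\gr_uK_0)$. For small $\epsilon>0$ there are valuations $u_\epsilon$, equal to $u$ on $K_0$, such that
$$A(u_\epsilon)\le A(u)+\epsilon A_{\bar\varphi}(\nu),\qquad u_\epsilon(f)\le u(f)+\epsilon\nu(\bar f)\quad(0\ne f\in R).$$
For each $f$, the second inequality is an equality once $\epsilon$ is small enough.
\end{lem}
\begin{proof}
On the residue field of $u$, the valuation $\nu$ is trivial or divisorial. So the lexicographic valuation $\omega(f)=(u(f),\nu(\bar f))$ is Abhyankar. Apply Theorem \ref{t-cut}, including the generators $z_i$ of $K_0$, and let $u_\epsilon$ be monomial with weights $u(y_i)+\epsilon\nu(\bar y_i)$. The assertions about $u_\epsilon(f)$ follow by expanding $f$ in the $y_i$. The $z_i$ keep their values and their algebraically independent initial forms. Finally, a single element computes $A$ on the whole cone, and testing $A_{\bar\varphi}(\nu)$ on its initial form gives the first inequality.
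\end{proof}

\subsection{Filtrations}
Let $\Lambda$ be a $\varphi$-stable $\kappa$-algebra with fraction field $K$. A \emph{filtration} is a function $F\colon\Lambda\to\bR\cup\{\infty\}$ with $F(f+g)\ge\min(F(f),F(g))$, $F(fg)\ge F(f)+F(g)$ and $F\ge0$ on $\kappa$. Put $\bar F(f)=\lim F(f^m)/m$.

\begin{defn}
We write $A_\varphi(F)\le a$ if, for all $e$ and all $s_i,t_i\in\Lambda$ $(1\le i\le P^e)$,
$$F\big(\det(\varphi^e(s_it_j))^q\big)\ge\sum_i\big(F(s_i)+F(t_i)\big)-(q-1)P^ea.$$
\end{defn}

By \eqref{e-basic}, this holds for a valuation with $A\le a$. The expression $\det(\varphi^e(s_it_j))^q$ is additive in each argument, and is $\kappa$-linear if $\kappa$ is perfect. We call $0\ne h\in\Lambda$ \emph{admissible} if $\Lambda[1/h]$ contains a chart. Such elements exist, and their nonzero multiples are admissible.

\begin{prop}\label{p-shilov}
Suppose that $\Lambda$ is stable under the Cartier maps $\varphi_1,\dots,\varphi_l$, and that $A_{\varphi_i}(F)\le a$ for all $i$. Let $h$ be admissible with $\bar F(h)<\infty$. Then there is a valuation $v$ of $K$ with $v\ge F$ on $\Lambda$, $v(h)=\bar F(h)$, and $A_{\varphi_i}(v)\le a$ for all $i$.
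\end{prop}
\begin{proof}
Let $\varphi$ be one of the $\varphi_i$. Call a pair of bases $(s,t)$ of $K$ over $K^p$ \emph{unimodular} if $\det\varphi(s_it_j)=1$. For such a pair, and $g\in\Lambda$ with all $gs_j,gt_j\in\Lambda$, we claim that $G=\bar F$ satisfies
\begin{equation}\label{e-dagger}
\sum_j\big(G(gs_j)+G(gt_j)\big)\le2P\,G(g)+(p-1)Pa.
\end{equation}
For $J=(j_0,\dots,j_{e-1})$ put $s_J=\prod_i s_{j_i}^{p^i}$, and define $t_J$ likewise. If $t=s^*$, then $\varphi^e(s_It_J)=\delta_{IJ}$. Replacing $s^*$ by $t$, one factor at a time, is a change of basis of determinant $1$ over $K^q$. Hence $\det(\varphi^e(g^qs_I\cdot g^qt_J))^q=g^{2qP^e}$. With $m=(q-1)/(p-1)$ we have, uniformly in $J$,
$$F(g^qs_J)\ge\sum_ip^i\bar F(gs_{j_i})+(q-m)\bar F(g)-o(q),$$
where an infinite value is read as an arbitrary real number. The same holds for $t_J$. Insert these bounds in the definition of $A_\varphi(F)\le a$, divide by $mP^{e-1}$, and let $e\to\infty$. This gives \eqref{e-dagger}.

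We now use the standard construction of multiplicative seminorms, as in \cite[\S1.2]{Ber}. If $G$ is a filtration with $G=\bar G$ and $G(f)<\infty$, put $G_f(x)=\sup_m(G(xf^m)-mG(f))$. This is a filtration with $G_f=\overline{G_f}\ge G$, $G_f(1)=0$ and $G_f(fx)=G(f)+G_f(x)$. Both this operation and increasing limits preserve \eqref{e-dagger}. By Zorn's lemma there is a maximal filtration $v=\bar v\ge\bar F_h$ which satisfies \eqref{e-dagger} for every $\varphi_i$, together with $v(1)=0$ and $v(hx)=\bar F(h)+v(x)$. Then $v_f=v$ whenever $v(f)<\infty$, so $v$ is a semivaluation. Let $\mathfrak p=v^{-1}(\infty)$. Every unimodular pair in $\Lambda_{\mathfrak p}$ satisfies
\begin{equation}\label{e-ddagger}
\sum_j(v(s_j)+v(t_j))\le(p-1)Pa.
\end{equation}

Suppose $\mathfrak p\ne0$. Localizing a chart in $\Lambda[1/h]$ at $\mathfrak p$ gives a local ring $(\cO,\mathfrak m)$ with $\mathfrak m\ne0$. An element of $\mathfrak m\setminus\mathfrak m^{[p]}$ belongs to a basis of $\cO$ over $\cO^p$, whose dual basis also lies in $\cO$. This contradicts \eqref{e-ddagger}. So $v$ is a valuation.

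Fix $t$. By \eqref{e-ddagger} we can choose a unimodular pair $(s,t)$ with $\sum v(s_j)$ within $\epsilon$ of its supremum. If $\varphi(f)=1$, then replacing $s_j$ by $f/s_j^*$ keeps the pair unimodular. Hence $v(f)\le v(s_j)+v(s_j^*)+\epsilon$. Summing over $j$ and applying \eqref{e-ddagger} to $(s,s^*)$ gives $v(f)\le(p-1)a+\epsilon$. Thus $A_\varphi(v)\le a$.
\end{proof}

\section{Abhyankar limit}

This section proves the following form of Theorem \ref{t-intro}.

\begin{thm}\label{t-abh}
Let $Q$ be as in Corollary \ref{c-cont}. Let $A(w)<\infty$, let $K_0$ be $w$-free, and let $\mathcal U$ be an open neighborhood of $w$. There is an Abhyankar valuation $u\in\mathcal U$, equal to $w$ on $K_0$, with $(A+Q)(u)\le(A+Q)(w)$.
\end{thm}

We use induction on $r(w)$, for all $\kappa$ and $K$ at once. The case $r(w)=0$ is trivial. So fix $r\ge1$, and assume the theorem for $r(w)<r$.

\subsection{Approximation}
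Let $K_0$ be $w$-free. The \emph{slice} of $w$ over $K_0$ is the set of valuations equal to $w$ on $K_0$. The \emph{level} of such a valuation $v$ is the least $m$ for which some element of $V_m$ has initial form transcendental over $\Frac(\gr_vK_0)$. It is $\infty$ if there is no such $m$.

\begin{lem}\label{l-open}
If $w$ has level $>m$, then every $v$ near $w$ in the slice has level $>m$ and agrees with $w$ on $V_m$.
\end{lem}
\begin{proof}
Let $(f_i)$ be a $w$-orthogonal basis of $V_m$. Every nonzero homogeneous element of $(\gr_wK_0)[\bar f_1,\bar f_2,\dots]$ is invertible. Choose finitely many homogeneous relations presenting this algebra, including the minimal polynomials of the $\bar f_i$, and lift them to polynomials $\Pi$ over $K_0$. The terms of $\Pi(f)$ have a common $w$-value, which is less than $w(\Pi(f))$. For $v$ near $w$, the value $v(\Pi(f))$ still exceeds the values of the terms. For the minimal polynomials this forces $v(f_i)=w(f_i)$, since otherwise their terms would have distinct values. So all the relations hold in $\gr_vK$. The resulting graded homomorphism to $\gr_vK$ is injective, which gives both claims.
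\end{proof}

\begin{lem}\label{l-dense}
Suppose that $A(w)<\infty$, $r(w)>0$, and $w$ has level $\infty$. For every $\eta>0$, each neighborhood of $w$ in the slice contains a valuation $v$ of finite level with $A(v)<A(w)+\eta$.
\end{lem}
\begin{proof}
Choose $K_0\subset K'\subset K_1=K'(x)\subset K$, with $x$ transcendental over $K'$ and $K/K_1$ finite. From a Cartier map $\varphi'$ of $K'$, define $\varphi_1(ax^i)=\varphi'(a)x^{(i+1)/p-1}$, where fractional powers are read as $0$. Fix a nonzero $K_1$-linear map $\psi\colon K\to K_1$. Changing $\varphi$ changes $A$ by a continuous function, so we may assume
\begin{equation}\label{e-psi}
\psi(g\varphi(f))=\varphi_1(\psi(g^pf))\qquad(f,g\in K).
\end{equation}
A nontrivial valuation has finite log discrepancy exactly when all Cartier maps are continuous, that is, when completion preserves the degree of imperfection. This is unaffected by finite extensions. So $w_1=w|_{K_1}$ has $A(w_1)<\infty$.

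Let $v_1$ be any nontrivial valuation of $K_1$ with $A(v_1)<\infty$, and let $\hat K_1$ be the completion. Formula \eqref{e-psi} extends $\varphi$ continuously to $K\otimes_{K_1}\hat K_1$. This algebra is reduced, because $g=\varphi(g^pf_0)$ when $\varphi(f_0)=1$. So it is the product of the completions $\hat K_v$ at the extensions $v$ of $v_1$, and $\psi=\sum\psi_v$. Put $\delta(v)=\inf_g(v_1(\psi_vg)-v(g))$. Comparing the norms of the two sides of $\psi_v\varphi=\varphi_1\psi_v$ gives $p\delta(v)-(p-1)A(v)=\delta(v)-(p-1)A(v_1)$. Hence $\delta(v)=A(v)-A(v_1)$. Consequently, for each $g\in K$, some extension $v$ satisfies
\begin{equation}\label{e-ext}
v(g)+A(v)\le v_1(\psi g)+A(v_1).
\end{equation}
By weak approximation, choose $g$ such that $w_1(\psi g)+A(w_1)$ is less than $w(g)+A(w)+\eta$, and less than $w'(g)+A(w')$ for every other extension $w'$ of $w_1$.

Using Hasse derivatives, define valuations $w^\rho(f)=\min_j(w_1(\partial^{[j]}f)+j\rho)$ for $f\in K'[x]$. Since $\partial^{[j]}\varphi_1=\varphi_1\partial^{[pj]}$, we have $A(w^\rho)\le A(w_1)$. Let $\rho_0\in\bR\cup\{\infty\}$ be the supremum of the $\rho$ with $w^\rho\ne w_1$, and let $\rho\uparrow\rho_0$ through numbers outside $\bQ\,w(K^\times)$. Then $w^\rho\to w_1$, and $w^\rho$ takes a value outside $\bQ\,w(K^\times)$. Choose extensions $v^\rho$ satisfying \eqref{e-ext}. They lie in the slice and have finite level. Along an ultrafilter they converge to an extension of $w_1$. By lower semicontinuity and the choice of $g$, this extension is $w$. Now \eqref{e-ext} gives $\lim A(v^\rho)<A(w)+\eta$.
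\end{proof}

\subsection{Valuations of high level}
For an Abhyankar valuation $u$, put $G=\gr_uR$ and $G_j=\gr_uV_j$. Then $\dim G_j=\dim V_j$, $G_iG_j\subset G_{i+j}$ and $\bar\varphi(G_j)\subset G_{j/p+C_0}$.

\begin{prop}\label{p-key}
For every $C$ there is a $C'$ with the following property. Let $u$ be Abhyankar, and let $\ell\ge1$ and $m\ge C'\ell$. Let $L\subset\bK_u$ be generated over $\kappa$ by at most $2n$ elements of $G_\ell$, with $r'=\operatorname{tr.deg}_L\bK_u\le r$. Assume that $G_{m-1}$ is algebraic over $L$, and that $G_{Cm}$ contains a transcendence basis of $\bK_u/\kappa$.

Then for every $b\in G$ transcendental over $L$, there is a divisorial valuation $\nu$ of $\bK_u/L$ with $A_{\bar\varphi}(\nu)\le0$ and $\nu(b)<0$.
\end{prop}
\begin{proof}
Suppose there is a sequence of counterexamples with $m/\ell\to\infty$ and $r'$ fixed. We suppress the index, write $\bK=\bK_u$ and $\varphi=\bar\varphi$, and fix a nonprincipal ultrafilter. The constants $C_i$ do not depend on the index.

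\emph{Step 1: Boundedness.} Put $L'=L(G_{m-1})$, a finite extension of $L$, and $W_t=L'G_{tm}$. We claim that
\begin{equation}\label{e-growth}
\dim_{L'}W_t\le C_1t^{r'}\qquad(t\ge1).
\end{equation}
Let $U=G_{m-1}$ and $d=n-r'$. We first prove the Freiman-type bound $\dim U^t\ge c_dt^d\dim U$. Extend to $L'$ the lexicographic valuation attached to $d$ algebraically independent elements of $U$. The values on $U$ form a finite set affinely spanning $\bQ^d$, with multiplicities $\mu(a)$ adding up to $\dim U$. Triangulate its convex hull using all its points as vertices. For each vertex $a$ choose a $d$-simplex $(a,a_1,\dots,a_d)$. The points $(t-\sum s_i)a+\sum s_ia_i$, with integers $s_i\ge1$ and $\sum s_i<t/2$, are pairwise distinct, even for different $a$. Each is a value on $U^t$ of multiplicity at least $\mu(a)$. The bound follows.

Now if $b_1,\dots,b_N\in G_{tm}$ are independent over $L'$, then $\bigoplus b_iU^t\subset G_{2tm}$. Since $\dim G_j\asymp j^n$, this gives \eqref{e-growth}.

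Next, $G_{C_2m}$ generates $\bK$ over $\kappa$. Indeed, let $x\subset G_{Cm}$ be a transcendence basis, and let $b_l\in G$ span $\bK$ over $\kappa(x)$. The elements $\beta x^Jb_l$, with $\beta\in\kappa$ and $0\le J_i<q$, span $\bK$ over $\kappa(x)^q$. So their images under $\varphi^e$ span $\bK$ over $\kappa(x)$, and for large $e$ these lie in $G_{C_2m}$. In particular, $\bK$ has a basis $(y_j)$ over $\bK^p$ inside $G_{C_3m}$.

Finally, $L$ is spanned over $L^q$ by elements of $G_{2nq\ell}$. Hence
\begin{equation}\label{e-gauge}
\varphi^e(LG_j)\subset LG_{j/q+C_4\ell}.
\end{equation}

\emph{Step 2: The limit field.} Let $L^*$ be the ultraproduct of the $L'$. Let $W^*$ be the union over $t$ of the ultraproducts of the $W_t$, and put $\bK^*=\Frac W^*$. The ring $W^*$ contains $r'$ algebraically independent elements and satisfies \eqref{e-growth}. So $\bK^*/L^*$ is finitely generated of transcendence degree $r'$. The field $L^*$ is $F$-finite and $[\bK^*:\bK^{*p}]=P$. Therefore $(y_j)$ is a basis of $\bK^*$ over $\bK^{*p}$. As $\varphi(y_j)\in W^*$, the maps $\varphi$ induce a Cartier map of $\bK^*$.

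Choose a chart $R^*$ of $\bK^*/L^*$, and $c\in W^*$ with $R^*\subset W^*[1/c]$. Say $c$ is represented by elements of $W_{t_0}$. Being a chart is expressed by finitely many identities. So for almost all indices, $c$ is admissible for $\Lambda=LG$, with ground field $L$.

\emph{Step 3: A valuation at which $b$ has a pole.} Fix such an index. On $\Lambda$ define $F(f)=-\min\{j/m: f\in LG_j\}$. By \eqref{e-gauge}, $A(F)\le2C_4\ell/m$. Also $\bar F(c)\ge-t_0$. For rational $\mu>0$ put $\chi(\mu)=\bar F(b^Nc^{N\mu})/N$, with $N$ sufficiently divisible. This function is concave, and $\chi(\mu)\ge\bar F(b)-t_0\mu$.

We also have $\limsup_{\mu\to0}\chi(\mu)<0$. To see this, complete $b$ to a transcendence basis over $L$ by $x_2,\dots,x_{r'}\in G$. View $\bK$ as the function field of a curve over $L(x_2,\dots,x_{r'})$. For nonconstant $\beta\in\Lambda$, multiply a basis of $\bK$ over $L(\beta,x_2,\dots,x_{r'})$ by monomials in $\beta$ and the $x_i$. Comparing with \eqref{e-growth} gives $-\bar F(\beta)\ge c'\deg\beta$, with $c'>0$ independent of $\beta$. Finally, $\deg(b^Nc^{N\mu})\ge N(\deg b-\mu\deg c)$.

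Hence there is a rational $\mu>0$ with $-(t_0+2)\mu<\chi(\mu)<-(t_0+1)\mu$. Put $\beta=b^Nc^{N\mu}$, with $N$ so large that $F(\beta)\ge-(t_0+2)N\mu$. Proposition \ref{p-shilov}, with $h=\beta$, gives a valuation $v\ge F$ with $v(b)/\mu+v(c)<-(t_0+1)$. Divide $v$ by $\max(1,v(c))$. It is trivial on $L'$, and
$$v(W_t)\ge-t,\qquad v(c)\le1,\qquad v(b)\le-\mu,\qquad A(v)\le2C_4\ell/m.$$
By the first part of Lemma \ref{l-compact} for $R^*$, these valuations have an ultralimit $v^*$ which is a valuation of $\bK^*/L^*$. It satisfies $A(v^*)\le0$.

Choose $b_0\ge1$ larger than all $|v^*(y_j)|$ and $|v^*(y_j^*)|$. For each index, enlarge $N$ and choose $e$ so that $l=N\mu/q$ lies in $[20b_0,20pb_0]$. Let $a\in T^e(\beta)$ have minimal $v$-value. By \eqref{e-gauge}, the elements $a$ define an element of $W^*$. By Lemma \ref{l-root},
\begin{equation}\label{e-a}
v(a)\le l(v(c)-1)+2b_0.
\end{equation}
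In particular $v^*$ is nontrivial, so $r(v^*)<r$.

\emph{Step 4: Specialization.} By the induction hypothesis and the remarks after Theorem \ref{t-cut}, there is a divisorial valuation $\nu^*$ of $\bK^*/L^*$ with $A(\nu^*)\le0$, as close to $v^*$ as we wish on $a$, $c$, $y_j$ and $y_j^*$. Its valuation ring is $R'_{(\pi)}$, where $R'$ is a finitely generated $L^*$-algebra and $\pi$ is a prime element.

By \cite[1.8, 2.5]{vdDS}, the ultraproduct of the rings $L'[X_1,\dots,X_s]$ is faithfully flat over $L^*[X_1,\dots,X_s]$, and prime ideals extend to prime ideals. So for almost all indices, a presentation of $R'$ specializes to an $r'$-dimensional domain in which $\pi$ is prime. This domain maps onto a subring of $\bK$ with fraction field $\bK$, and the map is injective by dimension. We obtain divisorial valuations $\nu$ of $\bK/L'$ which agree with $\nu^*$ on any prescribed finite set.

Choose $z_i\in R'$ reducing to a basis of the residue field of $\nu^*$ over its $p$-th powers. That they span is expressed by finitely many identities, and their number is $P/p$. So they have the same property for $\nu$. Thus the elements $z_i\pi^j$ $(0\le j<p)$ form an orthogonal basis for both $\nu^*$ and $\nu$. It follows that $A(\nu)=A(\nu^*)\le0$ for almost all indices. By Lemma \ref{l-root},
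$$l\big(\nu(b)/\mu+\nu(c)\big)\le\nu(a)+2b_0.$$
We may assume $|\nu(a)-v(a)|\le1$ and $|\nu(c)-v(c)|\le1/2$. Then \eqref{e-a} gives $\nu(b)<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-abh}]
Let $r(w)=r$. Enlarge $K_0$ so that $w$ has level $\infty$. Choose $m_0\ge1$ such that the generators of $K_0$ are ratios of elements of $V_{m_0}$, and
$$\cX=\{v: v=w\text{ on }K_0\text{ and on }V_{m_0}\}\subset\mathcal U.$$
By induction, it is enough to find $v\in\cX$ of finite level with $(A+Q)(v)\le(A+Q)(w)$. For $0\ne g\in V_m$ and $a\in\bR$, consider the compact set
$$\Sigma=\{v\in\cX: A(v)+v(g)/m\le a\}.$$

\begin{claim}\label{claim}
There is an $M$, independent of $(g,m,a)$, with the following property. Suppose that $g=1$, or that $a$ is the minimum of $A(v)+v(g)/m$ on $\cX$. If $\Sigma$ contains a valuation of finite level, then it contains one of level at most $M$.
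\end{claim}

\begin{proof}
Starting from $\Sigma_0=\Sigma$, we define compact sets $\Sigma_j$, fields $K_j$ and integers $m_j$. Let $m_j\ge m_{j-1}$ be minimal such that some member of $\Sigma_{j-1}$ has level $\le m_j$ over $K_{j-1}$. These members form a compact set by Lemma \ref{l-open}. Well-order $V_{m_j}$, and choose among them a valuation $v_j$ whose restriction to $V_{m_j}$ is lexicographically least. Adjoin to $K_{j-1}$ a maximal subset of $V_{m_j}$ for which the resulting field $K_j$ is $v_j$-free. Put
$$\Sigma_j=\{v\in\Sigma_{j-1}:v=v_j\text{ on }K_j\text{ and on }V_{m_j}\}.$$
Since $r(v_j)<r$, the induction hypothesis and Lemma \ref{l-open} give an Abhyankar valuation in $\Sigma_j$. So we can continue until $K_s$ has transcendence degree $n$, where $s\le r$. Put $u=v_s$.

It suffices to bound $m_s$. Suppose $m_s\to\infty$ along a sequence of data. After passing to a subsequence, there is a $j$ such that $m_j/m_{j-1}\to\infty$ while $m_s/m_j$ is bounded. Let $L$ be generated by the initial forms of the generators of $K_{j-1}$, and of the numerators and denominators chosen for $K_0$. Proposition \ref{p-key} applies with $(\ell,m)=(m_{j-1},m_j)$. For each $\nu$ that it provides, the valuations $u_\epsilon$ of Lemma \ref{l-deform} have $A(u_\epsilon)\le A(u)$. By Lemma \ref{l-open}, they agree with $u$ on $K_{j-1}$ and on $V_{m_{j-1}}$.

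If $\bar g$ is transcendental over $L$, take $b=\bar g$. Then $u_\epsilon(g)<u(g)$, which contradicts the minimality of $a$.

Otherwise $\nu(\bar g)=0$, so $u_\epsilon\in\Sigma_{j-1}$. Let $h$ be the first element of $V_{m_j}$ with $\bar h$ transcendental over $L$, and take $b=\bar h$. Then $u_\epsilon(h)<u(h)$, and $u_\epsilon\le u$ on all earlier elements. Choose $\epsilon$ with $u_\epsilon(h)\notin\bQ\,u(K_{j-1}^\times)$. Then $u_\epsilon$ has level $\le m_j$ over $K_{j-1}$, which contradicts the choice of $v_j$.
\end{proof}

First let $Q=0$. By Lemmas \ref{l-open} and \ref{l-dense}, the claim applies with $g=1$ and $a=A(w)+\eta$. As $\eta\to0$, a limit point of the resulting valuations has level $\le M$ and $A\le A(w)$. This proves the theorem for $Q=0$, for every valuation with $r(w)=r$.

In general, let $(g,m)\in\mathcal Q$, and let $w'$ minimize $A(v)+v(g)/m$ on $\cX$. If $w'$ has level $\infty$, then the case $Q=0$ and Lemma \ref{l-open} give an Abhyankar minimizer. So in either case, Claim \ref{claim} gives a minimizer of level $\le M$. Now let $w(g)/m\to Q(w)$. These minimizers stay in a fixed $\mathrm{Val}^b$. By Corollary \ref{c-cont}, a limit point $v$ has level $\le M$ and satisfies $(A+Q)(v)\le(A+Q)(w)$.
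\end{proof}

\section{Finite generation}\label{s-fg}

From now on $\kappa=k$. Put $N=n+1$.

\subsection{Adjoint algebras}
Let $S=\bigoplus_{m\ge0}S_mT^m\subset K[T]$ be a graded algebra with $S_0=k$. Given Cartier maps $\varphi_1,\dots,\varphi_l$ of $K$, put
$$\sigma(v)=\inf_{m>0}v(S_m)/m,\qquad B(v)=\max_iA_{\varphi_i}(v)+\sigma(v).$$

\begin{defn}\label{d-adj}
We call $S$ a \emph{log terminal adjoint algebra} if:
\begin{enumerate}
\item $\Frac S=K(T)$, and $S_m\subset V^m$ for some finite-dimensional $V\subset K$;
\item $S_m=\{f: v(f)\ge m\sigma(v)\text{ for all divisorial }v\}$;
\item $\varphi_i(S_{pm-p+1})\subset S_m$ for all $i$ and all $m\ge1$;
\item for each $f\in K^\times$ there is $C>0$ such that $|v(f)|\le CB(v)$ for all $v$.
\end{enumerate}
\end{defn}

\begin{thm}\label{t-fg}
If $k$ is uncountable, then a log terminal adjoint algebra is finitely generated.
\end{thm}

The Cartier maps $\Phi_i(fT^m)=\varphi_i(f)T^{(m+p-1)/p}$ preserve $S$; as before, fractional powers are read as $0$. For a valuation $v$ of $K(T)$, put $s(v)=\sigma(v|_K)+v(T)$. Testing $\Phi_i$ on $KT$ gives
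\begin{equation}\label{e-B}
B(v|_K)\le\max_iA_{\Phi_i}(v)+s(v).
\end{equation}
Fix a separating transcendence basis $x_1,\dots,x_N$ of $K(T)$ consisting of homogeneous elements of $S$.

\begin{lem}\label{l-bound}
For each $a$ there is a $C$ with the following property. Let $v\ge0$ on $S$, with $s(v)\le1$ and all $A_{\Phi_i}(v)\le a$. Then for every integer $j\ge1$:
\begin{enumerate}
\item every nonzero polynomial in $x$ of degree $\le j$ has value at most $Cj$;
\item there is a homogeneous $g\in S$ with $j\le\deg g\le j+C$ and $v(g)\le C+s(v)\deg g$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{e-B} and Definition \ref{d-adj}(4), the value of each fixed homogeneous element of $K(T)$ is bounded in terms of $a$. So $A_{dx}(v)$ is bounded above, where $dx=dx_1\wedge\dots\wedge dx_N$. Let $j<q\le pj$. Then $\varphi_{dx}^e$ sends a suitable monomial multiple of the polynomial to a nonzero constant, and \eqref{e-basic} gives (1).

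For (2), let $v_0$ be the Gauss extension of $v|_K$ with $s(v_0)=0$. Define $T^e$ using $\Phi_1$ and a homogeneous basis in $S$. Apply Lemma \ref{l-root} to $v_0$ and to an element of degree $qj$ whose value is $o(q)$.
\end{proof}

We shall apply Proposition \ref{p-shilov} to $\Lambda=S[z]$, with the Cartier maps $fz^j\mapsto\Phi_i(f)z^{j/p}$. Grade $\Lambda$ by total degree. Setting $z=1$ identifies $\Lambda_d$ with $S_{\le d}$. Fix a homogeneous $h_0\in S$ such that $h_0z$ is admissible.

Let $y$ be a closed point of a smooth variety on which $S$ consists of regular functions, and which is generically \'etale over a model of $K(T)$. The function $\ord_y$ on the spaces $S_{\le d}$ defines a homogeneous valuation of $\Lambda$. The $\Phi_i$ extend to this variety. If they are generators at $y$, then the log discrepancies of the valuation are at most $N$. In general one adds the multiplicity at $y$ of a fixed $\bQ$-divisor.

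\subsection{Zariski decomposition}

\begin{prop}\label{p-pl}
There are $f_1,\dots,f_M\in K^\times$ and an integer $I>0$ such that $I\sigma(v)\in\{v(f_1),\dots,v(f_M)\}$ for every divisorial valuation $v$ of $K$.
\end{prop}
\begin{proof}
Take $C$ from Lemma \ref{l-bound} with $a=N$, and fix an integer $\lambda>C+2$. Choose $D$ so that $[1,D]$ contains more than $(\lambda+N)^N$ disjoint intervals $[j,j+C]$. Sending a general point $y$ of a model of $K(T)$ to $\{f\in S_{\le D}:\ord_yf\ge\lambda\}$ defines a $\bG_m$-equivariant rational map $\gamma$ to a Grassmannian. In a homogeneous basis, its nonzero Pl\"ucker coordinates can be written as $\pi_iT^{a_i}$ with $\pi_i\in K^\times$.

Let $E$ be a prime divisor of $K$. Let $b>0$ and $j$ be coprime integers with $0\le b\sigma(\ord_E)-j<1/D$. We claim that
\begin{equation}\label{e-slope}
j/b=\ord_E(\pi_i/\pi_{i'})/(a_i-a_{i'})\quad\text{for some }i,i'\text{ with }a_i\ne a_{i'}.
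\end{equation}
This implies the proposition. An irrational $\sigma(\ord_E)$ would admit infinitely many such $j/b$, and if it is rational we may take $j/b=\sigma(\ord_E)$.

The Gauss extension $w$ of $b\ord_E$ with $w(T)=-j$ is the order along a prime divisor $E'$ of $K(T)$, and $0\le s(w)<1/D$. Take a smooth affine model $Y$ containing $E'$, with $S\subset\cO(Y)$, such that the $\Phi_i$ are generators off $E'$. Choose a homogeneous $g\in S$ with $w(g)<\deg g/D$. Choose a general $y\in E'$, so that $\ord_yg=w(g)$ and $\gamma$ is regular at $y$. Finally, choose a general smooth curve $y(t)$ through $y=y(0)$.

For all $\mu$ and $d$, let $F^\mu\Lambda_d$ be the limit in the Grassmannian of $\{f\in S_{\le d}:\ord_{y(t)}f\ge\mu\}$ as $t\to0$. It is a closed condition that a multilinear map send given subspaces into a given subspace. So these limits define a filtration $F\ge0$ with log discrepancies at most $N$. Moreover $F\le\ord_y$, and $F^\lambda\Lambda_D=\gamma(y)$.

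Apply Proposition \ref{p-shilov} to $h=h_0g^{M_1}z^{M_2}$. It gives $v\ge F$ with log discrepancies at most $N$ and
$$M_1v(g)+M_2v(z)\le\ord_yh_0+M_1w(g).$$
For $M_2\gg M_1\gg0$ we get $s(v)<1/D$ and $v(z)<1/D$. By Lemma \ref{l-bound}(2), there are more than $(\lambda+N)^N$ homogeneous elements $g_i\in S_{\le D}$, of distinct degrees, with $v(g_i)\le C+1$. None of them lies in $\gamma(y)$, since $v(g_iz^{D-\deg g_i})<\lambda$. But $\gamma(y)$ has codimension at most $(\lambda+N)^N$, so it is not a graded subspace. Therefore two Pl\"ucker coordinates of different weights both have the minimal $w$-value. This is \eqref{e-slope}.
\end{proof}

\begin{cor}\label{c-zar}
There are a smooth projective variety $W$, with function field $K'$ finite and separable over $K$, and a divisor $L$ on $W$, such that $\sigma(v|_K)=-v(L)$ for all divisorial valuations $v$ of $K'$.
\end{cor}
\begin{proof}
For each nonconstant $f=f_i^{\pm1}$, adjoin a root of $Y^I-fY-f$. This extension is separable, and it makes $v(f_i)$ divisible by $I$ in every value group. By \cite[Theorem 4.1]{dJ}, there is a further generically \'etale smooth projective alteration $W$ on which all $f_i/f_j$ are morphisms to $\bP^1$, and on which a simple normal crossing divisor supports the divisors of the $f_i$ and the poles of $V$.

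Consider the cone of monomial valuations at a closed point $x$, in parameters adapted to this divisor. There $\sigma$ is concave and upper semicontinuous, hence continuous in the interior and along segments to the boundary. Any two of the linear functions $v(f_i)$ are either identical or nowhere equal in the interior. By Proposition \ref{p-pl}, $I\sigma$ equals one of them on the whole cone. So $L=-\sum_E\sigma(\ord_E|_K)E$ is an integral divisor, and $S_m\subset H^0(mL)$. Taking all weights equal to $1$, we also see that $S_m$ contains sections of multiplicity $o(m)$ at $x$. Izumi's inequality now gives the claim for every divisorial $v$.
\end{proof}

By Definition \ref{d-adj}(2), the characteristic polynomial over $K$ of a section of $mL$ has its coefficients in $S$. So the section ring of $L$ is integral over $S$, and it remains to prove that $L$ is semi-ample.

\subsection{Semi-ampleness}

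\begin{lem}\label{l-curve}
Let $x$ be a point of an irreducible curve $\Gamma$ on a smooth projective variety. There is a constant $b$ such that every effective divisor $G$ satisfies
$$\mult_x\Gamma\cdot\ord_xG\le G\cdot\Gamma+b\ord_\Gamma G.$$
\end{lem}
\begin{proof}
Let $\mu=\ord_\Gamma G$. The $\mu$-th Taylor term of $G$ is a nonzero section of $\operatorname{Sym}^\mu\Omega^1\otimes\cO(G)$ on the normalization of $\Gamma$. It has at least $(\ord_xG-\mu)\mult_x\Gamma$ zeros. Now embed $\Omega^1$ as a subbundle of a sum of copies of an ample line bundle.
\end{proof}

In particular $L$ is nef, and it is big by Definition \ref{d-adj}(1). Let $\bP=\bP(\cO\oplus L)$, with tautological class $\xi$. This class is nef and big, and $S_{\le d}\subset H^0(d\xi)$. The two distinguished sections of $\bP\to W$ have classes $\xi$ and $\xi-L$. Their complement is a $\bG_m$-torsor $\bL\to W$. A curve meeting $\bL$ is $\xi$-trivial if and only if it is contained in $\bL$, and then it maps onto an $L$-trivial curve.

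\begin{prop}\label{p-sep}
There is $\delta>0$ such that for all $y,y'\in\bL$ and $0<\epsilon\le1$, one of the following holds.
\begin{enumerate}
\item[(i)] For all $d$, every $f\in S_{\le d}$ with $\ord_yf\ge\epsilon d$ has $\ord_{y'}f\ge\delta\epsilon d$.
\item[(ii)] There are $f\in S_{\le d}$ with $\ord_yf\ge\delta\epsilon d$ and with $\ord_{y'}f/d$ arbitrarily small.
\end{enumerate}
\end{prop}
\begin{proof}
By $\bG_m$-invariance, the valuations $u=\ord_y$ and $u'=\ord_{y'}$ of $\Lambda$ have log discrepancies at most some $a$ independent of $y,y'$. Let $F^\mu$ be spanned by the homogeneous $f\in\Lambda$ with $u(f)+u'(f)\ge\mu$. By multilinearity, $F$ has log discrepancies at most $2a$.

Put $\theta=\delta\epsilon$, with $\delta\le1/10$ to be chosen, and suppose (ii) fails. Then there is $0<\eta\le\theta$ such that $u'(f)<\eta d$ implies $u(f)<\theta d$ for $f\in\Lambda_d$. Choose a homogeneous $g\in S$ with $u'(g)<\eta\deg g$, and let $h=h_0(gz^{\deg g})^M$ with $M$ large. Whenever $h^j$ is written as a sum of elements of its degree, some summand has $u'<\eta j\deg h$. Thus $\bar F(h)\le2\theta\deg h$. Proposition \ref{p-shilov} gives a valuation $v\ge0$, with log discrepancies at most $2a$ and $s(v)+v(z)\le5\theta$, such that
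\begin{equation}\label{e-sum}
v(f)\ge u(f)+u'(f)-5\theta d\qquad(f\in S_{\le d}).
\end{equation}

Suppose also that $f\in S_{\le d}$ violates (i). Taking a power of $f$, we may assume that $d$ is large. Put $\lambda=\epsilon d/2$, so that $v(f)\ge\lambda$. By Lemma \ref{l-bound}(1), the subspace $\{v\ge\lambda\}$ of $S_{\le d}$ has codimension at least $c\lambda^N$, where $c>0$ is independent of $y,y',\epsilon,\delta$.

Let $H(j)$ be the codimension of $J_j=\{u'\ge\lambda+5\theta jd\}$ in $S_{\le jd}$. Since $u'(f)<\theta d$, the image of $fS_{\le(j-1)d}$ modulo $J_j$ has dimension at least $H(j-1)$. By \eqref{e-sum}, $v\ge\lambda$ on $fS_{\le(j-1)d}+J_j$. Hence $H(j)\ge H(j-1)+c\lambda^N$, and so
$$jc\lambda^N\le H(j)\le(\lambda+10\delta j\lambda+N)^N.$$
Fix $j>3^N/c$ and take $\delta=1/(10j)$. This is a contradiction.
\end{proof}

Call two points of $W$ \emph{equivalent} if they are equal or joined by a chain of $L$-trivial curves.

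\begin{prop}\label{p-rel}
Assume that $k$ is uncountable.
\begin{enumerate}
\item If $L$ is not big on a subvariety $Y\subset W$, then every point of $Y$ lies on an $L$-trivial curve in $Y$.
\item The equivalence relation is closed in $W\times W$.
\item $L$ is torsion on every equivalence class.
\end{enumerate}
\end{prop}
\begin{proof}
For $y\in\bL$, let $\Xi(y)\subset\bL$ be the closed set of those $y'$ which satisfy Proposition \ref{p-sep}(i) for every rational $\epsilon\in(0,1]$.

We first show that $\Xi(y)$ is proper. Otherwise it contains a curve whose closure $\Gamma$ has $\xi\cdot\Gamma>0$. By (i), vanishing to order $\delta\epsilon d$ along $\Gamma$ imposes $O((\epsilon d)^N)$ conditions on $S_{\le d}$ as $d\to\infty$. The same bound holds on $H^0(d\xi)$, with order $\delta\epsilon d/2$. Indeed, for trace-dual bases $(b_i),(b_i^*)$ of $K'/K$ and a fixed homogeneous $g_0\in S$, we have $g_0f=\sum\operatorname{Tr}(g_0b_i^*f)b_i$ with all traces in $S$.

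On the other hand, fix a sufficiently ample $H$ on $\bP$, and $m$ with $m\xi-H$ effective. By Fujita's vanishing theorem, for $l\le d/4m$ the class $(d-m(l+1))\xi+H$ has at least $cd$ sections with independent restrictions to $\Gamma$. Take $N-1$ sections of $H$ cutting out $\Gamma$ generically and one not vanishing on it. Multiply the former sections by the monomials of degree $l$ in these, and by the $(l+1)$-st power of a section of $m\xi-H$. We obtain at least $c'dl^{N-1}$ sections of $d\xi$, no nontrivial combination of which has order more than $Cl$ along $\Gamma$. Taking $l$ proportional to $\epsilon d$, with $\epsilon$ small, gives a contradiction.

(1) The open sets on which (i) fails cover $\bL\setminus\Xi(y)$, and finitely many of them suffice. So (ii) holds with a single slope $\epsilon_0>0$ at every $y'\notin\Xi(y)$. By Lemma \ref{l-curve}, $\xi\cdot\Gamma\ge\epsilon_0\mult_y\Gamma$ for each curve $\Gamma\ni y$ not contained in $\Xi(y)$. If $L|_Y$ is not big, neither is $\xi$ on $\bP|_Y$. So its Seshadri constant vanishes at each $y\in\bL|_Y$. Therefore some complete curve in $\bL|_Y$ passes through $y$, which proves (1).

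(2) Let $[y]$ be the set of points joined to $y$ by chains of complete curves in $\bL$. By Lemma \ref{l-curve}, (ii) is impossible for $y'\in[y]$. So $[y]$ is the connected component of $\Xi(y)$ containing $y$. The proof of (1), applied to curves $Y$, shows that $[y]$ maps onto an equivalence class in $W$.

The condition $y'\in[y]$ defines a countable union of constructible subsets of $\bL\times\bL$, by the theory of Chow varieties. So does its negation. Indeed, it says that $y'$ is outside the connected component of $y$ in some finite intersection of the closed sets defining $\Xi(y)$, and each such intersection varies constructibly with $y$. As $k$ is uncountable, the condition is constructible. Hence the relation on $W$ is constructible. It is also a countable increasing union of closed sets, given by chains of bounded degree. So it is closed.

(3) The group $\bG_m$ permutes the sets $[y]$. The stabilizer of $[y]$ is finite, say of order $m$, and it acts transitively on the fibers of $[y]\to W$. So the image of $[y]$ in the torsor of $mL$ maps to the class by a finite universal homeomorphism. Thus $p^emL$ is trivial on the class for large $e$.
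\end{proof}

We use three results which are special to characteristic $p$.
\begin{itemize}
\item[(K1)] \cite[Theorem 1.9]{Kee}. Call a nef line bundle on a projective scheme \emph{EWM} if a proper map to an algebraic space contracts exactly the subvarieties on which it is not big. A nef line bundle is EWM if its restriction to the closure of the union of these subvarieties is EWM.
\item[(K2)] \cite[Theorem 6]{Kol12}. A finite set-theoretic equivalence relation on an algebraic space of finite type over $k$ has a geometric quotient.
\item[(CT)] \cite[Theorem 1.1]{CT}. For a projective morphism of Noetherian $\mathbb F_p$-schemes, a line bundle which is semi-ample on every fiber is relatively semi-ample.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t-fg}]
We show by Noetherian induction that each reduced closed $Y\subset W$ has a map onto a proper algebraic space $Z_Y$ whose fibers are the intersections of $Y$ with the equivalence classes. By Proposition \ref{p-rel}(1), such a map makes $L|_Y$ EWM.

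Suppose $L$ is big on some component of $Y$. The locus in (K1) is then a proper closed subset, so $L|_Y$ is EWM. On the target of the associated Stein map, our relation induces a closed relation with finite classes. Its quotient exists by (K2), and we take it as $Z_Y$.

Otherwise, a general hyperplane section $Y'\subset Y$ meets every class that meets $Y$, by Proposition \ref{p-rel}(1). The resulting map of sets $Y\to Z_{Y'}$ has closed graph, which is finite and bijective over $Y$. So the map becomes a morphism after composing with a power of Frobenius. This completes the induction.

Let $W\to Z$ be the Stein factorization of $W\to Z_W$. By Proposition \ref{p-rel}(3), $L$ is torsion on the closed fibers. Since $k$ is uncountable, it is torsion on all fibers. Applying (CT) on an \'etale cover of $Z$, we find that a multiple of $L$ descends to $Z$. By Proposition \ref{p-rel}(1), the descended bundle is nef and big on every closed irreducible subspace. It is ample by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}. So $L$ is semi-ample, and its section ring is finitely generated. That ring is integral over $S$, so $S$ is finitely generated by the Artin--Tate lemma.
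\end{proof}

\section{Canonical models}

Let $X$ be a normal projective model of $K$, and let $H$ be a base point free Cartier divisor on $X$, possibly zero. Let $\mu_1,\dots,\mu_l\in K$ be a basis of $H^0(H)$, so that $v(H)=-\min_iv(\mu_i)$. Fix a nonzero $n$-form $\theta$, and put
$$S_m=\{f\in K:\ord_E(f\theta^m)+m\ord_E(H)\ge0\text{ for all prime divisors }E\text{ of }K\}.$$
The Cartier maps $\varphi_i=\varphi_\theta(\mu_i^{p-1}\,\cdot)$ give
$$B(v)=A_\theta(v)+v(H)+\sigma(v).$$
By the definition of $S$, we have $B(\ord_E)\ge1$ for all $E$.

\begin{prop}\label{p-can}
If $S$ has transcendence degree $n+1$, then it is a log terminal adjoint algebra and is finitely generated.
\end{prop}
\begin{proof}
The ring $S$ is integrally closed in $K(T)$, so $\Frac S=K(T)$. It lies in the section ring of a very ample divisor on $X$. This gives Definition \ref{d-adj}(1), and (2) is clear. At the generic point of any $E$, the Cartier operator maps $\omega^{pm-p+1}(pmH)$ to $\omega^m(mH)$, which gives (3).

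For (4), choose a chart $R$ for $\varphi_\theta$ whose generators include $f^{\pm1}$, the $\mu_i^{\pm1}$ and a basis of $V$. Put $\|v\|=-v(V_1)\geq0$. It is enough to show that $B\ge c\|\cdot\|$ for some $c>0$. If $\|v\|=0$, then $v\ge0$ on $R$, and so $B(v)\ge0$. If no $c$ works, there are therefore valuations $v_i$ with $\|v_i\|=1$ and $\limsup B(v_i)\le0$. They lie in some $\mathrm{Val}^b$. By Corollary \ref{c-cont}, a limit point $w$ is nontrivial and has $B(w)\le0$. Apply Theorem \ref{t-abh} to $\sigma$, with $K_0$ maximal. By Lemma \ref{l-open} we can keep the values of the $\mu_i$ fixed. We obtain a nontrivial Abhyankar valuation $u$ with $B(u)\le0$.

Write $u=v_\alpha$ in a monomial cone, as in Theorem \ref{t-cut}. On this cone $B$ is homogeneous and concave, hence Lipschitz near $\alpha$. By Dirichlet's theorem there are integer vectors $\beta$ arbitrarily close to large multiples of $\alpha$. For these, $B(v_\beta)<1$. But $v_\beta$ is a positive integer multiple of some $\ord_E$, a contradiction.

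To apply Theorem \ref{t-fg}, it remains to check that $S$ commutes with an algebraically closed extension $k'/k$. A valuation $\ord_{E'}$ of $Kk'$ restricts on $K$ to the trivial valuation or to a positive integer multiple of some $\ord_E$. In the first case its center lies in the smooth locus on which the form in question is a generator. In the second, $A_\theta$ does not increase under restriction. So elements of $S$ satisfy the conditions over $k'$. Conversely, the conditions along the divisors $E_{k'}$ already cut out $S\otimes_kk'$.
\end{proof}

In this situation $Z=\operatorname{Proj}S$ is a normal projective model of $K$. It carries an ample $\bQ$-Cartier divisor $D$ with $\sigma(v)=-v(D)$.

\begin{lem}\label{l-canonical}
Suppose that $H=0$, or that $Z\dashrightarrow X$ is a morphism. Then $K_Z+H=D$, and $Z$ has canonical singularities.
\end{lem}
\begin{proof}
Define $\Delta$ by $K_Z+\Delta+H=D$, where $K_Z=\operatorname{div}\theta$. Then $B$ is the log discrepancy of $(Z,\Delta)$. Since $B(\ord_E)\ge1$, we have $\Delta\le0$, and it suffices to show that $\Delta=0$.

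Suppose $E_0$ has coefficient $-a<0$ in $\Delta$. Choose an effective Cartier divisor $G$ containing $E_0$ with multiplicity one. Choose an open set $Z^\circ$ meeting $E_0$, on which $Z$ is smooth, $G=E_0$ and $\Delta=-aE_0$. Let $\mathcal I$ be the ideal of its complement. By Definition \ref{d-adj}(4), $v(G)\le CB(v)$ for some integer $C$. For small rational $\epsilon>0$ and divisible $m$, ampleness of $D$ gives a section $f$ of $\cO(mD+m\epsilon G)\otimes\mathcal I^{2Cm\epsilon}$ which does not vanish along $E_0$. For every prime divisor $E$,
$$\ord_Ef/m-\sigma(\ord_E)\ge\epsilon(2C\ord_E\mathcal I-\ord_EG).$$

We claim that the right side is at least $1-B(\ord_E)$, provided $\epsilon\le\min(a,1/2C)$. If the center of $E$ meets $Z^\circ$, this follows from $B(\ord_E)\ge1+a\ord_EG$. Otherwise $\ord_E\mathcal I\ge1$. Then either $\ord_EG\le2C$ and the right side is nonnegative, or $B(\ord_E)-1\ge\ord_EG/2C$. The claim says that $f\in S_m$. But $\ord_{E_0}f<m\sigma(\ord_{E_0})$, a contradiction.
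\end{proof}

\begin{proof}[Proof of Theorem \ref{t-gentype}]
Apply Proposition \ref{p-can} and Lemma \ref{l-canonical} with $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mod}]
A modification as in the theorem is the relative $\mathrm{Proj}$ of the algebra of pluricanonical forms regular along all divisors over $X$. So it is unique, and local solutions glue. We may therefore assume that $X$ is projective.

Let $H_0$ be very ample, with sections $h_0,\dots,h_n$ defining a finite separable map to $\bP^n$. Take $H=MH_0$ with $M\ge2n+4$. Pulling back forms from $\bP^n$ shows that $S$ has transcendence degree $n+1$, and that the same holds with $M-1$ in place of $M$. By Lemma \ref{l-canonical}, it is enough to prove that $Z\dashrightarrow X$ is a morphism.

Suppose not. On a smooth projective alteration dominating $Z$ and $X$, there is then a curve $\Gamma$ with $D\cdot\Gamma=0$ and $H_0\cdot\Gamma>0$. Let $\Lambda\subset K[T,U^{\pm1}]$ be spanned by the $fT^mU^j$ with $\ord_E(f\theta^m)+j\ord_E(H_0)\ge0$ for all $E$. It is stable under $\Phi(fT^mU^j)=\varphi_\theta(f)T^{(m+p-1)/p}U^{j/p}$, and its part with $j=Mm$ is $S$. Let $F$ be the filtration by powers of the ideal $(h_0U,\dots,h_nU)$. Extracting $q$-th powers of these generators from the arguments of $\Phi^e$ shows that $A_\Phi(F)\le2(n+1)$.

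For $fT^mU^j\in\Lambda$, let $o(f)$ be the order along $\Gamma$ of $f$, viewed as a rational section of $mD+(j-Mm)H_0$. If $j<Mm$, this section is regular, because all $fh_i^{Mm-j}$ lie in $S_m$. By Lemma \ref{l-curve}, the infimum $c$ of $o(f)/(Mm-j)$ over such elements is positive. The homogeneous valuation $v_0=o+c(j-Mm)$ is nonnegative on $\Lambda$. For $j\le Mm$ this is clear. For $j>Mm$, multiply a power of the element by a power of one nearly attaining $c$, so that the product lies in $S$. Since $v_0(h_iU)\ge c$, we have $F\le v_0/c$. Also $v_0(g)=0$ for some homogeneous $g\in S$ of positive degree, because $D$ is ample on $Z$.

Apply Proposition \ref{p-shilov} to a fixed admissible element times a high power of $g$. We get a valuation $v\ge F$ with $A_\Phi(v)\le2n+2$ and $\sigma(v|_K)+v(T)+Mv(U)\le1$. Since $A_\theta(v|_K)\le A_\Phi(v)+v(T)$ and $v(U)-v(H_0)\ge1$, we obtain
$$B(v|_K)\le2n+3-M<0.$$
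This contradicts Definition \ref{d-adj}(4).
\end{proof}

\end{document}
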